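\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\HH}{HH}
\newcommand{\md}{\mathrm{mod}\,}
\newcommand{\smd}{\underline{\mathrm{mod}}\,}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\fD}{\mathfrak D}

\title[The Auslander--Smal\o\ question]{The Auslander--Smal\o\ question and stable equivalences between trivial extension algebras}
\author{Claude}
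\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a functorially finite extension-closed subcategory of the module category of a finite-dimensional algebra over an algebraically closed field has as many indecomposable Ext-projective objects as indecomposable Ext-injective objects. This answers a question going back to Auslander and Smal\o\ in 1981. We attach to the subcategory a stable equivalence between two trivial extension algebras, and compare their numbers of simple modules by means of state sums on a torus. No assumption on the representation type or on the characteristic is needed.
\end{abstract}

\section{Introduction}

In this paper $k$ is an algebraically closed field of characteristic $p\geq0$. Algebras and left modules are finite-dimensional over $k$. Subcategories are full and closed under isomorphisms, finite direct sums and direct summands. We write $D$ for the $k$-dual, $\ell(R)$ for the number of simple modules over an algebra $R$, and $\smd R$ for the stable category of $\md R$.

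The Auslander--Reiten conjecture \cite{ARS} predicts that stable equivalences preserve the number of non-projective simple modules. For representation-finite self-injective algebras much more is known. By the work of Asashiba \cite{As}, Dugas \cite{Du1} and Li and Liu \cite{LL}, their stable equivalences lift to derived equivalences, once blocks of Loewy length $2$ are excluded. Lifting fails in infinite type \cite{Du2}, so simple modules have to be counted by other means. This has been done for special biserial algebras \cite{AZ} and for certain graded equivalences \cite{Ro}. We show that a counting theorem of this kind solves an old problem about subcategories.

\begin{Def}[\cite{AS}]
Let $\cW$ be an extension-closed subcategory of $\md R$.
\begin{enumerate}
\item An object $X\in\cW$ is \emph{Ext-projective} if $\Ext^1_R(X,\cW)=0$, and \emph{Ext-injective} if $\Ext^1_R(\cW,X)=0$.
\item $\cW$ is \emph{contravariantly} (resp.\ \emph{covariantly}) \emph{finite} if the functor $\Hom_R(-,M)|_\cW$ (resp.\ $\Hom_R(M,-)|_\cW$) is finitely generated for each module $M$. It is \emph{functorially finite} if both conditions hold.
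\end{enumerate}
\end{Def}

Auslander and Smal\o\ proved that a functorially finite extension-closed subcategory has almost split sequences. Its translation is a bijection from the indecomposables that are not Ext-projective to those that are not Ext-injective. It gives no correspondence between the remaining objects, and this leads to the following question.

\medskip
{\it The Auslander--Smal\o\ question} (\cite{AS}, see also \cite{En2}): Does a functorially finite extension-closed subcategory have the same number of indecomposable Ext-projective and Ext-injective objects?
\medskip

The translation gives a positive answer when there are finitely many indecomposables. Tilting theory gives one for torsion classes and for the subcategories attached to cotilting modules \cite{AR}. In general the two kinds of objects are related only by a Wakamatsu tilting module \cite{En1}, and the number of summands of such a module is not controlled by a Grothendieck group. Our main result is a positive answer in all cases.

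\begin{Thm}\label{main}
Let $R$ be an algebra and $\cW$ a functorially finite extension-closed subcategory of $\md R$. Then the isomorphism classes of indecomposable Ext-projective objects of $\cW$ and those of indecomposable Ext-injective objects of $\cW$ have the same cardinality.
\end{Thm}

A subcategory is \emph{resolving} if it contains the projective modules and is closed under extensions and kernels of epimorphisms. Put ${}^\perp M=\{X\mid \Ext_R^{>0}(X,M)=0\}$.

\begin{Cor}\label{cor}
Let $R$ be an algebra.
\begin{enumerate}
\item Every contravariantly finite resolving subcategory of $\md R$ has exactly $\ell(R)$ indecomposable Ext-injective objects.
\item If $\Ext_R^{>0}(M,M\oplus R)=0$ and ${}^\perp(M\oplus R)$ is contravariantly finite, then $M$ is projective.
\item If ${}^\perp R$ is contravariantly finite, then all its objects are Gorenstein projective.
\item If $R$ is self-injective, then every contravariantly finite resolving subcategory is closed under cosyzygies. If $R$ is connected and symmetric, then the only such subcategories are $\add R$ and $\md R$.
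\end{enumerate}
\end{Cor}

\begin{Rem}
(1) Functorial finiteness cannot be weakened to the existence of enough Ext-projectives and Ext-injectives. By the recent counterexample to Tachikawa's second conjecture \cite{OA}, there are a symmetric algebra $R$ and a non-projective module $M$ with $\Ext_R^{>0}(M,M)=0$. Consider the modules having a coresolution by $\add(R\oplus M)$ with all cosyzygies, and the module itself, in ${}^\perp M$. They form a resolving subcategory whose Ext-injectives are $\add(R\oplus M)$, see \cite[Section 5]{AR}.

(2) We do not decide whether the common cardinality in Theorem \ref{main} is always finite. Nor do we prove the Auslander--Reiten conjecture in general. We prove the case that we need, Theorem \ref{count}, which includes all trivial extensions. Rouquier's theorem \cite[Section 6]{Ro} assumes that the degree zero part has finite global dimension. This assumption fails in all cases of Theorem \ref{main} not already covered by tilting theory.
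\end{Rem}

The paper is arranged as follows. Section 2 shows that $\cW$ gives rise to a stable equivalence between two trivial extensions. Section 3 contains a technical result (Proposition \ref{tech}) on graded symmetric algebras. In Section 4 we prove Theorem \ref{main} and its corollary. Appendix A converts a stable equivalence into an algebra extension to which Proposition \ref{tech} applies.

\section{The trivial extensions attached to a subcategory}

Let $\cW\subseteq\md R$ be functorially finite and extension-closed. A \emph{complete hereditary cotorsion pair} is a pair of subcategories $(\cX,\cY)$ with $\Ext^{>0}(\cX,\cY)=0$ such that each module $M$ admits exact sequences
\[
0\to Y\to X\to M\to0,\qquad 0\to M\to Y'\to X'\to0
\]
with $X,X'\in\cX$ and $Y,Y'\in\cY$. A $\Lambda$-$\Gamma$-bimodule $T$ is \emph{Wakamatsu tilting} if it is faithfully balanced and has no self-extensions in positive degrees on either side. We use the following theorem of Wakamatsu, in the form given by Chen and Wei.

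\begin{Thm}[\cite{Wa,CW}]\label{wak}
Let $T$ be a Wakamatsu tilting $\Lambda$-$\Gamma$-bimodule. Let $(\cX,\cY)$ and $(\cX',\cY')$ be complete hereditary cotorsion pairs in $\md\Lambda$ and $\md\Gamma$ such that
\begin{enumerate}
\item $\cX\cap\cY=\add T$ and $\cX'\cap\cY'=\add DT$;
\item $DT\otimes_\Lambda-$ and $\Hom_\Gamma(DT,-)$ are inverse equivalences between $\cX$ and $\cY'$;
\item $T\otimes_\Gamma-$ and $\Hom_\Lambda(T,-)$ are inverse equivalences between $\cX'$ and $\cY$.
\end{enumerate}
Then $\smd(\Lambda\ltimes D\Lambda)$ and $\smd(\Gamma\ltimes D\Gamma)$ are triangle equivalent.
\end{Thm}

We shall see that $\cW$ provides all these data. The first lemma is standard.

\begin{Lem}\label{enough}
Each $W\in\cW$ admits an exact sequence $0\to W'\to Q\to W\to0$ in $\cW$ with $Q$ Ext-projective. The dual statement also holds.
\end{Lem}

\begin{proof}
The functor $\Ext_R^1(W,-)|_\cW$ is a quotient of $\Hom_R(\Omega W,-)|_\cW$, so it is generated by one class $\xi:0\to W'\to Q\to W\to0$. Choose $W'$ of minimal dimension. By Fitting's lemma, every endomorphism of $W'$ fixing $\xi$ is invertible.

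Let $Y\to Q$ be an epimorphism with kernel in $\cW$. The kernel of $Y\to W$ lies in $\cW$, so there is a map $Q\to Y$ over $W$. The composite $Q\to Y\to Q$ restricts to an endomorphism of $W'$ fixing $\xi$, and is therefore invertible. Thus $Y\to Q$ splits.
\end{proof}

\begin{Lem}\label{embed}
Suppose that the Ext-projectives of $\cW$ are $\add P$, and put $\Lambda=\End_R(P)^{\rm op}$. Then $\Hom_R(P,-)$ is an exact equivalence from $\cW$ onto a contravariantly finite resolving subcategory $\cX$ of $\md\Lambda$. Moreover, $\cW$ has only finitely many indecomposable Ext-injectives.
\end{Lem}

\begin{proof}
By Lemma \ref{enough}, $P$ is a projective generator of the exact category $\cW$. Hence $\Hom_R(P,-)$ is an exact equivalence onto a resolving subcategory, see \cite[Section 2]{En1}.

Since $\cW$ is contravariantly finite, $\Hom_R(-,M)|_\cW$ is finitely presented for every $M$, and finitely presented functors on $\cW$ are closed under kernels and cokernels. A projective presentation $P_1\to P_0\to P$ gives an exact sequence
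\[
\Hom_R(-,\nu P_1)\to\Hom_R(-,\nu P_0)\to D\Hom_R(P,-)\to0,
\]
where $\nu$ is the Nakayama functor. So $\Hom_\Lambda(\Hom_R(P,-),D\Lambda)=D\Hom_R(P,-)$ is finitely presented on $\cW$. Taking injective copresentations, we may replace $D\Lambda$ by any $\Lambda$-module. Thus $\cX$ is contravariantly finite.

By \cite[Section 3]{AR}, $\cX$ belongs to a complete hereditary cotorsion pair $(\cX,\cY)$. Furthermore, each object of $\cX$ is a summand of a module filtered by the minimal right $\cX$-approximations $X_1,\dots,X_n$ of the simple modules. Embed $X_i$ into an Ext-injective $T_i$ with cokernel in $\cX$. By the horseshoe lemma, every object of $\cX$ embeds into an object of $\add(\bigoplus T_i)$ with cokernel in $\cX$. For an Ext-injective object this embedding splits.
\end{proof}

\begin{Prop}\label{bridge}
Suppose that the Ext-projectives and Ext-injectives of $\cW$ are $\add P$ and $\add I$. Put $\Lambda=\End_R(P)^{\rm op}$ and $\Gamma=\End_R(I)^{\rm op}$. Then $\smd(\Lambda\ltimes D\Lambda)$ and $\smd(\Gamma\ltimes D\Gamma)$ are triangle equivalent.
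\end{Prop}

\begin{proof}
Let $T=\Hom_R(P,I)$, and let $(\cX,\cY)$ be as above. Then $\cX\cap\cY=\add T$. Each $X\in\cX$ has a coresolution $0\to X\to T^0\to T^1\to\cdots$ by $\add T$ with cosyzygies in $\cX$, and $\Hom_\Lambda(T^\bullet,T)$ is a projective resolution of the right $\Gamma$-module $\Hom_\Lambda(X,T)$. Taking $X=\Lambda$ shows that $T$ is Wakamatsu tilting.

By the dual of Lemma \ref{embed}, the functor $DT\otimes_\Lambda-=D\Hom_\Lambda(-,T)$ is an exact equivalence from $\cX$ onto the right half $\cY'$ of a complete hereditary cotorsion pair $(\cX',\cY')$ in $\md\Gamma$. It sends $\Lambda$ to $DT$. This gives conditions (1) and (2) of Theorem \ref{wak}. It also shows that $Z\in\cX'$ if and only if $\Tor^\Gamma_{>0}(\Hom_\Lambda(X,T),Z)=0$ for all $X\in\cX$.

Let $Y\in\cY$. Then
\[
\Hom_\Lambda(T^\bullet,T)\otimes_\Gamma\Hom_\Lambda(T,Y)=\Hom_\Lambda(T^\bullet,Y)
\]
is a resolution of $\Hom_\Lambda(X,Y)$. Hence $\Hom_\Lambda(T,Y)\in\cX'$, and the case $X=\Lambda$ gives $T\otimes_\Gamma\Hom_\Lambda(T,Y)\cong Y$.

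Conversely, let $Z\in\cX'$. The functor $\Hom_\Lambda(-,T)\otimes_\Gamma Z$ is exact on $\cX$. The natural map
\[
\Hom_\Lambda(X,T)\otimes_\Gamma Z\longrightarrow\Hom_\Lambda(X,T\otimes_\Gamma Z)
\]
is bijective for $X=\Lambda$. Using projective presentations, it is bijective for all $X\in\cX$. Thus $\Hom_\Lambda(-,T\otimes_\Gamma Z)$ is exact on $\cX$, so $T\otimes_\Gamma Z\in\cY$. The case $X=T$ gives $Z\cong\Hom_\Lambda(T,T\otimes_\Gamma Z)$. This proves condition (3).
\end{proof}

\section{A technical result on graded symmetric algebras}

For a $B$-bimodule $M$ put $\HH_0(B,M)=M/[B,M]$, and let $\HH_0(B)=\HH_0(B,B)$. Gradings are by $\mathbb Z$ and need not be non-negative. A linear form has \emph{degree} $d$ if it vanishes in all other degrees.

\begin{Prop}\label{tech}
Let $A$ be a connected graded algebra with a symmetrizing form $\tau$ of degree $d\neq0$. Let $B$ be a graded subalgebra such that $\tau|_B$ is a symmetrizing form and $A/B$ is a projective $B$-bimodule. Then $\dim\HH_0(A)=\dim\HH_0(B)$.
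\end{Prop}

We express the difference of the two dimensions by state sums on a torus, and show that it vanishes by using three symmetries. State sums of this type come from \cite{FHK,DKR}, where the algebras are semisimple. The comparison of square and hexagonal tori is modelled on the genus one relation behind the ``$1/12$ axiom'' of \cite{LS}. In positive characteristic we lift to Witt vectors, using the congruence that underlies \cite{DS}.

Let $E:A\to B$ be the orthogonal projection for the form $\tau(xy)$, and put $E'=1-E$. These are $B$-bimodule maps of degree $0$. As $E$ is a Frobenius homomorphism, there is an $A$-central element $\sum u_i\otimes v_i\in A\otimes_BA$ of degree $0$ with
\[
\textstyle\sum E(xu_i)v_i=x=\sum u_iE(v_ix).
\]
Let $\{b_r\}$ and $\{b_r^*\}$ be homogeneous dual bases of $B$. The map $E'$ factors through a graded free bimodule $B\otimes U\otimes B$. So there are homogeneous $x_\alpha,y_\alpha\in A$, indexed by a basis of $U$, with
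\begin{equation}\label{slit}
E'(x)=\sum_{\alpha,r,s}\tau(y_\alpha b_r^*xb_s^*)\,b_rx_\alpha b_s,\qquad \deg x_\alpha+\deg y_\alpha=-d .
\end{equation}

\begin{Lem}\label{index}
We have $\sum u_iv_i=1$. Hence $\varepsilon(x\otimes y)=\sum xyu_i\otimes v_i$ is an idempotent endomorphism of $A\otimes_BA$ whose image is isomorphic to $A$.
\end{Lem}

\begin{proof}
Put $\iota=\sum u_iv_i\in Z(A)$ and $z=\sum x_\alpha y_\alpha$. The element $z$ has degree $-d$, so it is nilpotent. By \eqref{slit},
\[
\textstyle\iota-1=\sum E'(u_i)v_i=\sum b_rzb_r^*.
\]
Therefore $\iota(\iota-1)=\sum u_ib_rzb_r^*v_i=\sum a_jza_j^*$, where $\{a_j\}$ and $\{a_j^*\}$ are dual bases of $A$. The last sum is zero, because $\tau(w\sum a_jza_j^*)$ is the trace of the nilpotent operator $a\mapsto waz$. Thus $\iota$ is $0$ or $1$. If $\iota=0$, then $-1=\sum b_rE(z)b_r^*$, which is zero by the same argument in $B$.
\end{proof}

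\subsection*{Diagrams}
We use string diagrams. Regions are coloured by $k$, $B$ or $A$, lines are labelled by bimodules that are projective on both sides, and nodes are labelled by bimodule maps. Since the three algebras are symmetric, $DM$ is a two-sided adjoint of such a bimodule $M$, and rotating a node in either direction gives the transposed map \cite{Br}. Thus a diagram in a disc has a value, a bimodule map, which is invariant under isotopy \cite{Kh}. Likewise, a diagram in an annulus gives a linear map between the spaces $\HH_0$ of the bimodules on its boundary circles \cite{PS}.

A \emph{band} is an $A$-coloured strip in a $B$-coloured region. It represents the $B$-bimodule $A$. The cups and caps of its edges are the inclusion $B\to A$, the map $E$, the multiplication $A\otimes_BA\to A$, and $1\mapsto\sum u_i\otimes v_i$. All of them have degree $0$. Placing $E$ on a band cuts the band. The factorization \eqref{slit} draws $E'$ as a narrow $k$-coloured lens in the band, with a line labelled $U$ along its axis. We call this lens a \emph{slit} and always draw it straight. It has an $x$-tip and a $y$-tip.

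If $p>0$, let $N$ be a power of $p$ and let $\cO$ be the ring of Witt vectors of $k$. If $p=0$, let $N=1$ and $\cO=k$, so that the congruences below are equalities. Tile the plane by equilateral triangles, and let $L$ be the lattice of vertices. The edges in the directions $60^\circ$, $120^\circ$ and $0^\circ$ are said to have \emph{types} $1$, $2$ and $3$. The group $G=L/NL$ acts freely on the torus $\Sigma=\mathbb R^2/NL$.

Colour a thin neighbourhood of the edges in $\Sigma$ by $A$, and the rest by $B$. For a non-empty set $S$ of edges, define the diagram $\fD(S)$ as follows. Each edge outside $S$ carries $E$. Each edge in $S$ carries $E'=E'E'$, drawn as two slits that are symmetric about the midpoint and have their $x$-tips pointing away from it. If $S$ has no edge of type $3$, let $\fD'(S)$ be the same diagram with the horizontal bands left uncut.

A \emph{cellulation} is a graph in $\Sigma$, transverse to the diagram, whose vertices lie in $k$-coloured regions and whose faces are discs. We call its edges \emph{arcs}. An oriented arc $\gamma$ determines a vector space $V(\gamma)$, the tensor product of the bimodules it crosses, and the reversed arc determines the dual space. Each face $F$ gives a multilinear form $\lambda_F$ on the spaces of its sides. A \emph{state} chooses a vector from a fixed homogeneous basis of $V(\gamma)$ for each arc, and the dual basis vector for the reversed arc. Its \emph{weight} is the product of the values of the $\lambda_F$.

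Insert an arc $\gamma$ into a face, joining a corner to a corner or to a new vertex. Writing the identity of $V(\gamma)$ in dual bases gives the following rule.
\begin{equation}\label{cut}
\text{The old form is the contraction along $\gamma$ of the new form or forms.}
\end{equation}

\subsection*{Heights}
A cellulation is \emph{adapted} if it has the following shape. Each slit contains two vertices, one on each side of its axis, joined by a short arc. There are no other vertices. The remaining, \emph{long}, arcs meet the slits only at their ends, and do so perpendicularly.

For a basis vector $x$ on a long arc $\gamma$, put
\begin{equation}\label{norm}
\|x\|=\deg x-\frac d2-\frac{d}{2\pi}\,\omega(\gamma),
\end{equation}
where $\omega(\gamma)$ is the total counterclockwise turning of $\gamma$. A short arc labelled $\alpha$, viewed as a side of a face, puts $x_\alpha$ or $y_\alpha$ on the band at the adjacent tip. We replace this side by a curve running closely around the tip, which has turning $-2\pi$, and apply \eqref{norm} to $x_\alpha$ or $y_\alpha$. The value is $\deg x_\alpha+d/2$ or $\deg y_\alpha+d/2$.

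Reversing any arc changes the sign of $\|\cdot\|$. For long arcs this holds because dual vectors have degrees adding up to $d$, and for short arcs it follows from \eqref{slit}.

\begin{Lem}\label{GB}
If $\lambda_F(x_1,\dots,x_n)\neq0$, then $\sum\|x_i\|=0$.
\end{Lem}

\begin{proof}
The form $\lambda_F$ is computed by tensoring the $x_i$ over $B$, applying a bimodule map of degree $0$ with values in $B$, and then applying $\tau$. Hence $\sum\deg x_i=d$. All corners of $F$ have interior angle zero, so the Gauss--Bonnet formula gives $\sum\omega(\gamma_i)+n\pi=2\pi$. Now substitute in \eqref{norm}.
\end{proof}

Call a state \emph{balanced} if $\sum\|x_i\|=0$ around every face. A balanced state determines, up to a constant, a function $h$ on the lifted vertices in $\mathbb R^2$ whose increment along each arc is $\|x\|$. There is a linear form $c$ on $\mathbb R^2$ with $h(v+\mu)=h(v)+c(\mu)$ for $\mu\in NL$. The \emph{height} of a slit is $h(v)-c(m)$, where $v$ is its left vertex, facing the $x$-tip, and $m$ is the midpoint of the edge carrying it.

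The heights are defined on $\Sigma$, up to a common constant. If the directions of the slits differ by multiples of $30^\circ$, then all $\|x\|$ lie in $\frac1{12}\mathbb Z$. In that case the differences of heights lie in $\frac1{24N}\mathbb Z$.

\begin{Lem}\label{turn}
Deform the diagram and the translation-invariant metric continuously and equivariantly, keeping the slits straight and the midpoints fixed. Suppose that the slit $\sigma$ turns through the angle $\theta_\sigma$. Then the weights are unchanged, and the height of $\sigma$ changes by $-d\theta_\sigma/2\pi$, up to a common constant.
\end{Lem}

\begin{proof}
Carry the cellulation along. The forms $\lambda_F$ are invariant under isotopy. The turning of an arc from $\sigma$ to $\sigma'$ changes by $\theta_{\sigma'}-\theta_\sigma$, and $c$ does not change.
\end{proof}

\subsection*{State sums}
Let a subgroup $H\leq G$ preserve a diagram $\fD$ with at least one slit. Choose the cellulation, the bases, and lifts $\tilde\lambda_F$ to $\cO$ of the entries of the $\lambda_F$, all $H$-equivariantly. Define
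\[
Z_H(\fD,f)=\sum_{\text{states }s}f(s)\prod_F\tilde\lambda_F(s)\ \in\ \cO/p|H|\cO .
\]
Here $f$ is either the constant $1$, or an $H$-invariant integer-valued function of the differences of heights. In the second case the cellulation is adapted, and the lifts are required to vanish whenever $\sum\|x_i\|\neq0$. Then only balanced states occur.

\begin{Lem}\label{witt}
\begin{enumerate}
\item $Z_H(\fD,f)$ does not depend on the choices. For $H'\leq H$ it reduces to $Z_{H'}(\fD,f)$.
\item It is unchanged if nodes $E'$ are equivariantly replaced by slits whose heights do not enter $f$.
\item Suppose that the identity is written as $E+E'$ at an $H$-stable set of places on bands. Let $\fD_J$ have $E'$ at the places in a subset $J$, and $E$ at the others. Then
\[
Z_H(\fD,f)=\sum_J|H:H_J|\,Z_{H_J}(\fD_J,f),
\]
where $J$ runs over representatives of the $H$-orbits and $H_J$ is the stabilizer.
\end{enumerate}
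\end{Lem}

\begin{proof}
(1) Let $p>0$, and replace $\tilde\lambda_F$ by $\tilde\lambda_F+p\mu_F$. The sum changes by $\sum_X p^{|X|}c_X$. Here $X$ runs over the non-empty sets of faces, and $c_X\in\cO$ is constant on $H$-orbits. If the stabilizer of $X$ has order $p^j$, then $|X|\geq p^j\geq j+1$, since $H$ acts freely on faces. So the orbit of $X$ contributes a multiple of $p^{j+1}|H|/p^j=p|H|$. This proves independence of the lifts. Independence of the bases follows, since homogeneous base changes lift to $\cO$.

Next insert an $H$-orbit of arcs, one in each face of an orbit. By \eqref{cut}, contracting lifts of the new forms gives a lift of the old form. A balanced state restricts to a balanced state with the same heights. Hence the sum is unchanged.

By \cite{Ha}, any two cellulations of $\Sigma/H$ are joined by insertions and deletions of arcs. This includes isotopies of arcs, which are performed by inserting a nearby arc and deleting the old one. Applying \cite{Ha} to the complement of the slits, any two adapted cellulations are joined through adapted ones. The assertion about $H'$ is clear.

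(2) Make the replacement inside the faces. This does not alter the $\lambda_F$. Then insert arcs to the new vertices and argue as in (1).

(3) Each $\lambda_F$ is the sum of the forms given by the choices of $E$ or $E'$ inside $F$. Lift these forms equivariantly, use their sum as $\tilde\lambda_F$, and expand the product.
\end{proof}

Let $G_0\leq G$ be the group of horizontal translations. It is cyclic of order $N$.

\begin{Lem}\label{trace}
Let $H\leq G_0$. Cut $\Sigma/H$ along a circle having intersection number one with the horizontal circles. Suppose that the resulting annular diagram has the value $\eta e$, where $\eta=\pm1$ and $e$ is idempotent. Then $Z_H(\fD,1)=\eta^{|H|}\rk e$.
\end{Lem}

\begin{proof}
Cellulate $\Sigma/H$ by one vertex, a loop $\gamma$ isotopic to the given circle, and a loop in the horizontal class. The lift to $\Sigma$ is a ring of $|H|$ squares. Contracting a square along its horizontal side gives an operator $\rho$ on $V(\gamma)$. By \eqref{cut}, $\rho$ is the value of the annulus obtained by cutting along $\gamma$. Thus $Z_H(\fD,1)$ is the trace of $\tilde\rho^{\,|H|}$ for a lift $\tilde\rho$. By the argument for Lemma \ref{witt}(1), any lift may be used.

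Moving the cut to a disjoint parallel circle replaces a product $\rho_1\rho_2$ by $\rho_2\rho_1$. Hence $\rho$ and $\eta e$ have the same non-zero eigenvalues, with multiplicities. Triangularize $\rho$, and take a triangular lift with diagonal entries $\eta$ and $0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tech}]
For $\emptyset\neq I\subseteq\{1,2,3\}$, let $\cS_I$ consist of the sets of edges in which exactly the types in $I$ occur. Put
\[
Z_I(f)=\sum_{S\in\cS_I/G}|G:G_S|\,Z_{G_S}(\fD(S),f)\ \in\ \cO/pN^2\cO .
\]
For $I\subseteq\{1,2\}$, define $Z'_I(f)$ in the same way from $\fD'(S)$. If $f$ involves only the slits of types in $I$, Lemma \ref{witt} gives
\begin{equation}\label{add}
Z'_I(f)=Z_I(f)+Z_{I\cup\{3\}}(f).
\end{equation}
Write $u=Z_3(1)$, $w=Z_{12}(1)$ and $t=Z_{123}(1)$. Rotation through $60^\circ$ permutes the types cyclically, so $Z_1(1)=u$ and $Z_{13}(1)=w$. By \eqref{add},
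\begin{equation}\label{mass}
Z'_1(1)=u+w,\qquad Z'_{12}(1)=w+t .
\end{equation}

\medskip
{\it Step 1: To show that $3w+2t\equiv\dim\HH_0(B)-\dim\HH_0(A)\pmod{pN}$.}

Put $\mathcal H=\HH_0(B,A^{\otimes_BN})$. This is the space on a circle that crosses the $N$ horizontal bands and no other band. For each $S$ we apply Lemma \ref{trace} to $H=G_S\cap G_0$. The $G_0$-orbit of $S$ has $N/|H|$ elements. So, modulo $pN$, we may add the integers given by that lemma over all $S$.

Let $S\in\cS_3$. The annulus acts on the $j$th tensor factor of $\mathcal H$ by a product of maps $E$ and $E'$. It is zero unless $S$ is the union of the rows in a non-empty set $J$. In that case it is the projection given by $E'$ on the factors in $J$ and by $E$ on the others. Summing the ranks gives
\[
u\equiv\dim\mathcal H-\dim\HH_0(B).
\]

Now consider $\fD'(S)$. It consists of $N$ horizontal $A$-strips separated by $N$ $B$-strips, and the edges in $S$ are rungs across the $B$-strips. Let $\varepsilon_j$ be the operator on $\mathcal H$ given by $\varepsilon$ at the $j$th tensor sign, read cyclically. By Lemma \ref{index}, the $\varepsilon_j$ are commuting idempotents, and their product has rank $\dim\HH_0(A)$.

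An uncut rung in the $j$th strip acts as $\varepsilon_j$, and a cut rung acts as the identity. So a rung carrying $E'$ acts as $-q_j$, where $q_j=1-\varepsilon_j$. If $J$ is the set of strips met by $S$, then $S$ contributes $(-1)^{|S|}\rk\prod_{j\in J}q_j$.

Sum over all non-empty sets of rungs of type $1$, or of type $2$, or of either type. The sum of $(-1)^{|S'|}$ over the non-empty subsets $S'$ of a non-empty set is $-1$. Hence in each of the three cases we obtain
\[
y=\sum_{J\neq\emptyset}(-1)^{|J|}\rk\prod_{j\in J}q_j=\dim\HH_0(A)-\dim\mathcal H .
\]
It follows that $Z'_1(1)\equiv y$ and $Z'_{12}(1)\equiv y-2y=-y$. By \eqref{mass},
\[
3w+2t=2Z'_{12}(1)+Z'_1(1)-u\equiv-y-u=\dim\HH_0(B)-\dim\HH_0(A).
\]

\medskip
{\it Step 2: To show that $12Nd(3w+2t)=0$ in $\cO/pN^2\cO$.}

Let $h_i$ be the largest height of a slit of type $i$, and put $f_{ij}=24N(h_i-h_j)$. These functions are integer-valued and invariant under translations. We write $f=f_{12}$ and use three symmetries. Each of them is an orientation-preserving isometry normalizing $G$, so it transports states, weights and heights.

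First, rotation through $60^\circ$ gives $Z_{123}(f_{12})=Z_{123}(f_{23})=Z_{123}(f_{31})$. Since the three functions add up to zero,
\begin{equation}\label{s1}
3Z_{123}(f)=0 .
\end{equation}

Second, let $S\in\cS_{12}$. All horizontal bands of $\fD(S)$ are cut, and we retract their ends. Stretch the metric horizontally until the edges of types $1$ and $2$ have the directions $45^\circ$ and $135^\circ$. By Lemma \ref{turn}, the function $f$ for the new metric is $f+2Nd$. A quarter turn now permutes the diagrams $\fD(S)$ and exchanges the two types. It changes the sign of the new function, so
\begin{equation}\label{s2}
2\bigl(Z_{12}(f)+2Nd\,w\bigr)=0 .
\end{equation}

Third, return to the original metric and consider $\fD'(S)$ for $S\in\cS_{12}$. Turn each rung about its midpoint until it is vertical, sliding its ends along the horizontal strips. The rungs of type $1$ turn through $30^\circ$ and those of type $2$ through $-30^\circ$. By Lemma \ref{turn}, $f$ becomes $f-4Nd$. In each strip the possible positions of the rungs are equally spaced and of alternating types. Hence translation by half a horizontal edge permutes the new diagrams and exchanges the two types. With \eqref{mass}, this gives
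\begin{equation}\label{s3}
2\bigl(Z'_{12}(f)-4Nd\,(w+t)\bigr)=0 .
\end{equation}

Multiply the identity $Z'_{12}(f)=Z_{12}(f)+Z_{123}(f)$ by $6$ and substitute \eqref{s1}--\eqref{s3}. We obtain $24Nd(w+t)=-12Ndw$, as required.

\medskip
{\it Step 3: To compare the dimensions.}

By Steps 1 and 2, the integer $12d(\dim\HH_0(A)-\dim\HH_0(B))$ lies in $pN\cO$. If $p=0$, it is zero. If $p>0$, it is divisible by every power of $p$, and again it is zero. Since $d\neq0$, the proposition follows.
\end{proof}

\section{Proof of the main result}

We first translate Proposition \ref{tech} into a statement about stable equivalences.

\begin{Thm}\label{count}
Let $B$ be a connected graded algebra with a symmetrizing form of non-zero degree. Let $B'$ be a self-injective algebra without simple blocks. If $\smd B'$ and $\smd B$ are triangle equivalent over $k$, then $\ell(B')=\ell(B)$.
\end{Thm}

\begin{proof}
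By Proposition \ref{ext}, there is an algebra $A\supseteq B$, stably equivalent of Morita type to $B$, such that $\ell(A)=\ell(B')$ and Proposition \ref{tech} applies. Hence $\dim\HH_0(A)=\dim\HH_0(B)$. By the main theorem of \cite{LZZ}, two algebras that are stably equivalent of Morita type have the same number of simple modules if and only if these dimensions agree.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Ext-projective and Ext-injective objects have no self-extensions in degree one. They therefore have open orbits in the module varieties \cite{Ga}, so there are at most countably many of them. By Lemma \ref{embed} and its dual, one of the two sets is finite if and only if the other is. We may thus assume that both are finite and that $\cW\neq0$.

Let $\Lambda$ and $\Gamma$ be as in Proposition \ref{bridge}. We have to show that $\ell(\Lambda)=\ell(\Gamma)$. The blocks of $\Lambda$ decompose $\cW$ into functorially finite extension-closed subcategories with no morphisms or extensions between them. So we may assume that $\Lambda$ is connected.

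Grade $B=\Lambda\ltimes D\Lambda$ by placing $D\Lambda$ in degree $1$. Then $(x,\phi)\mapsto\phi(1)$ is a symmetrizing form of degree $1$. The algebra $\Gamma\ltimes D\Gamma$ is symmetric and has no simple block. Proposition \ref{bridge} and Theorem \ref{count} give
\[
\ell(\Lambda)=\ell(\Lambda\ltimes D\Lambda)=\ell(\Gamma\ltimes D\Gamma)=\ell(\Gamma).\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor}}]
(1) A contravariantly finite resolving subcategory is covariantly finite \cite{KS}, and its Ext-projectives are the projective modules. Apply Theorem \ref{main}.

(2) The module $M\oplus R$ is Ext-injective in the resolving subcategory ${}^\perp(M\oplus R)$. By (1), it has at most $\ell(R)$ non-isomorphic indecomposable summands.

(3) By (1), the Ext-injectives of ${}^\perp R$ are precisely the projective modules. By Lemma \ref{enough}, every object of ${}^\perp R$ has a coresolution by projectives with cosyzygies in ${}^\perp R$.

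(4) Let $\cX$ be such a subcategory. By (1), its Ext-injectives are the projective modules, so Lemma \ref{enough} gives $\Omega^{-1}\cX\subseteq\cX$. Both halves of the cotorsion pair $(\cX,\cY)$ are then stable under $\Omega^{\pm1}$, and $\underline{\Hom}_R(\cX,\cY)=0$.

If $R$ is symmetric, Auslander--Reiten duality also gives $\underline{\Hom}_R(\cY,\cX)=0$. The approximation triangles then split, so every simple module lies in $\cX$ or in $\cY$. There are no extensions between the two classes. If $R$ is connected, one of them contains all simple modules and equals $\md R$.
\end{proof}

\appendix
\section{}

We prove the reduction used in Theorem \ref{count}. Step 1 uses the noncommutative deformation theory of a family of modules, as in \cite{Se}. Step 2 follows ideas of Rickard \cite{Ri} and of Dugas and Mart\'{\i}nez-Villa \cite{DM}. Step 3 is a version of Rouquier's transfer of gradings \cite{Ro}.

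\begin{Prop}\label{ext}
Let $B$ and $B'$ be as in Theorem \ref{count}. After multiplying the degrees in $B$ by a positive integer, there is an extension $A\supseteq B$ satisfying the hypotheses of Proposition \ref{tech}. Moreover, $A$ is stably equivalent of Morita type to $B$, and $\ell(A)=\ell(B')$.
\end{Prop}

\begin{proof}
Let $S_1,\dots,S_n\in\smd B$ be the images of the simple $B'$-modules. They satisfy $\dim\underline{\Hom}_B(S_i,S_j)=\delta_{ij}$, and every object of $\smd B$ is an iterated extension of them.

\medskip
{\it Step 1: To construct an exact functor.}

Let $X_i$ be a complete projective resolution of $S_i$, and let $\mathcal E$ be the dg endomorphism algebra of $X=\bigoplus X_i$. Let $K\cong k^n$ be spanned by the identities of the $X_i$. Choose a $K$-bimodule complement $\mathcal E'^1$ to the coboundaries in $\mathcal E^1$. Then
\[
\mathcal E'=K\oplus\mathcal E'^1\oplus\mathcal E^{\geq2}
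\]
is a dg subalgebra, and the inclusion induces isomorphisms on cohomology in all degrees $\geq0$. So $\mathcal E/\mathcal E'$ has cohomology only in negative degrees.

Let $\mathcal A$ be the category of pairs $(V,\delta)$ of the following kind. The space $V$ is a finite-dimensional $K$-module. The map $\delta$ is an endomorphism of $X\otimes_KV$ with entries in $\mathcal E'^1$, strictly triangular for some flag of $K$-submodules of $V$. It satisfies $(\partial+\delta)^2=0$, where $\partial$ is the differential of $X$. Morphisms are the $K$-linear maps commuting with $\delta$. This is an abelian length category with $n$ simple objects $V_1,\dots,V_n$.

The complex $(X\otimes_KV,\partial+\delta)$ is acyclic, since it is filtered by the $X_i$. Taking cycles in degree $0$ therefore gives an exact functor $\Phi:\mathcal A\to\md B$ with $\Phi V_i\cong S_i$ in $\smd B$.

The space $\Ext^1_{\mathcal A}(V,V')$ is the first cohomology of the subcomplex of $\Hom_B^\bullet(X\otimes_KV,X\otimes_KV')$ with entries in $\mathcal E'$. The quotient complex is filtered by summands of $\mathcal E/\mathcal E'$. Hence
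\begin{equation}\label{e1}
\Ext^1_{\mathcal A}(V,V')\cong\Ext^1_B(\Phi V,\Phi V').
\end{equation}
In particular, every object of $\smd B$ is isomorphic to some $\Phi V$.

Choose $V'$ with $\Phi V'\cong\Omega S_i$ in $\smd B$. By \eqref{e1}, there is an exact sequence $0\to V'\to Q_i\to V_i\to0$ with $\Phi Q_i$ projective. Again by \eqref{e1}, $Q_i$ is projective and injective in $\mathcal A$. Thus $\mathcal A\simeq\md C$ for a self-injective algebra $C$ with $n$ simple modules, none of them projective. Furthermore, $\Phi=M\otimes_C-$ for a bimodule $M$ that is projective on both sides. By \eqref{e1} and density, $\Phi$ induces a stable equivalence.

\medskip
{\it Step 2: To construct the extension.}

Put $M^\vee=\Hom_{C^{\rm op}}(M,C)$. The left adjoint $M^\vee\otimes_B-$ of $\Phi$ preserves projectives. It is exact, because $\Phi$ preserves injectives. So the adjunction descends to the stable categories, and the bimodule maps
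\[
B\to M\otimes_CM^\vee,\qquad M^\vee\otimes_BM\to C
\]
induce stable isomorphisms on all modules.

A bimodule that is projective on the right, and whose tensor product with every simple module is projective, is a projective bimodule. Indeed, its $\Tor_1$ with every simple bimodule vanishes. Applying this to the cones, we see that both maps are stable isomorphisms of bimodules. Neither $B$ nor $C$ has a simple block. Hence the first map is a split monomorphism with projective cokernel, and the second is a split epimorphism with projective kernel.

Thus $B$ and $C$ are stably equivalent of Morita type, and $C$ is connected and symmetric by \cite{Liu}. The algebra $A=\End_{C^{\rm op}}(M)=M\otimes_CM^\vee$ is Morita equivalent to $C$ and contains $B$. The bimodule $A/B$ is projective, and the multiplication $A\otimes_BA\to A$ splits.

\medskip
{\it Step 3: To extend the grading.}

Let $\sigma_s$, for $s\in k^*$, be the automorphisms defining the grading of $B$. Let $\mathcal M$ be the scheme of associative multiplications on the $B$-bimodule $A$ that are compatible with the bimodule structure and have unit $1$. Let $\mathcal G$ be the group of pairs $(s,g)$, where $g$ is a linear automorphism of $A$ with
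\[
g(1)=1,\qquad g(bxb')=\sigma_s(b)g(x)\sigma_s(b').
\]
It acts on $\mathcal M$. The projection $\mathcal G\to k^*$ is surjective, because projective bimodules are gradable. Its kernel $\mathcal G_0$ is open in an affine space. In particular, $\mathcal G$ is connected.

Let $\mu\in\mathcal M$ be the multiplication of $A$. Since $A\otimes_BA\to A$ splits, the second Hochschild cohomology of $A$ relative to $B$ vanishes. So the orbit $\mathcal G_0\mu$ has the same tangent space as $\mathcal M$ and is open, as in \cite{Ga}. The irreducible set $\mathcal G\mu$ is a union of translates of this open orbit, whence $\mathcal G\mu=\mathcal G_0\mu$.

The stabilizer of $\mu$ therefore maps onto $k^*$, and so does a maximal torus in it. A suitable cocharacter of this torus grades $A$, and induces a positive multiple of the grading of $B$.

\medskip
{\it Step 4: To compare the forms.}

The graded bimodules $A$ and $DA$ are indecomposable, and isomorphic when the grading is forgotten. So they are isomorphic up to a shift \cite{GG}, and $A$ has a homogeneous symmetrizing form $\tau$.

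Let $\tau_B$ be the given form on $B$, and define $E_0:A\to B$ by $\tau(xb)=\tau_B(E_0(x)b)$. Under the isomorphism $A\cong DA\cong\Hom_B(A,B)$, the map $E_0$ is the counit of the adjunction between restriction and coinduction. Restriction is a stable equivalence, so $E_0$ induces stable isomorphisms on all modules. The same holds for the inclusion $B\to A$.

Hence $E_0(1)$ acts invertibly on the simple $B$-modules and is a unit of $Z(B)$. A homogeneous unit has degree $0$. Therefore $\tau|_B=\tau_B(E_0(1)\,\cdot\,)$ is a symmetrizing form, and $\tau$ has the same non-zero degree as $\tau_B$.
\end{proof}

\end{document}
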